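\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\mod}[1]{\ ({\rm mod}\ #1)}
\newcommand{\e}{{\rm e}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\leg}[2]{\big(\tfrac{#1}{#2}\big)}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{Sums of three cubes and a powerful number}
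\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every sufficiently large integer $n$ is shown to be the sum of three positive cubes and a powerful number, where the powerful number has the shape $d^3w^2$ with $d\le(\log n)^{O(1)}$. For each $k$, every large integer is also the sum of a square, a powerful number and a $k$-th power. The proofs combine Hooley's method for roots of congruences, genus theory for a binary quadratic form which is chosen after the integer it has to represent, and the recent zero-free half-plane for Dirichlet and Hecke $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{A square and several cubes}

The heuristics of Hardy and Littlewood suggest that the equation
\begin{equation}\label{eq:conj}
n=x^3+y^3+z^3+w^2
\end{equation}
is soluble in positive integers for every large $n$. The strongest theorem of this kind in the literature goes back to Watson~\cite{Watson72}, who showed in 1972 that a square and \emph{five} cubes suffice. Vaughan~\cite{Vaughan} later gave a lower bound of the expected order for the number of such representations. In Watson's theorem the reciprocals of the exponents add up to $13/6$. As soon as one cube is removed this sum drops below $2$, and then not even square-root cancellation on the minor arcs would make the circle method succeed. The results we know of at or below this threshold involve at least two squares. Examples are the theorem of Linnik~\cite{Linnik72} and Hooley~\cite{Hooley81} on two squares and three cubes, and the results obtained by Golubeva's method~\cite{Wooley}.

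\subsubsection*{Powerful numbers}

A positive integer is \emph{powerful} if it is divisible by the square of each of its prime factors, or equivalently if it has the form $d^3w^2$. There are $\sim\zeta(3/2)\zeta(3)^{-1}X^{1/2}$ powerful numbers up to $X$, so they outnumber the squares only by a constant factor. Replacing the square in Watson's theorem by a powerful number therefore leaves the barrier just described in place, and as far as we know five cubes has remained the record for this problem too. We bring the number of cubes down to three, for which the sum of the reciprocal exponents is $3/2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every sufficiently large integer $n$ can be written as
\[
n=x^3+y^3+z^3+d^3w^2,
\]
where $x,y,z,w$ are positive integers and $d\le(\log n)^C$ is a prime.
\end{theorem}

Thus~\eqref{eq:conj} is soluble up to a polylogarithmic coefficient in front of the square. The value $C=10^6$ is admissible, and we have not tried to reduce it. Our method does not give $d=1$, or even bounded $d$, so it does not settle~\eqref{eq:conj} itself.

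\begin{corollary}
The least $s$ such that every large integer is the sum of a powerful number and $s$ positive cubes is either $2$ or $3$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives $s\le3$. Only $O(X^{5/6})$ integers up to $X$ are the sum of a powerful number and at most one positive cube.
\end{proof}

Heath-Brown~\cite{HB}, answering a question of Erd\H os and Ivi\'c, proved that every large integer is a sum of at most three powerful numbers. Sums of two powerful numbers have density zero (see~\cite{Blomer}). A simpler version of our argument shows that the third summand can be confined to a very thin set.

\begin{theorem}\label{thm:kth}
Let $k\ge1$ be fixed. Every sufficiently large integer $n$ can be written as
\[
n=x^2+d^3y^2+z^k,
\]
where $x,y,z$ are positive integers and $d\le(\log n)^{18k+18}$ is a prime.
\end{theorem}

Here the coefficient cannot be dropped in general, since Jagy and Kaplansky~\cite{JK} found infinitely many positive integers not of the form $x^2+y^2+z^9$.

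Both theorems depend on the zero-free half-plane $\re s>7/8$ recently established by OpenAI~\cite{OpenAI}, which we state in Section~\ref{sec:primes}. Any fixed zero-free half-plane $\re s>\sigma$ with $\sigma<1$ would serve, with different exponents of $\log n$. All the other inputs are classical.

\subsection*{Notations}

Throughout, $n$ is a large integer, $\cL=\log n$ and $\cL_2=\log\log n$, and $o(1)$ refers to $n\to\infty$. The letters $p$, $\ell$ and $d$ are reserved for primes from now on. We write $\omega(M)$ for the number of distinct primes dividing $M$, and $\e(\alpha)=\e^{2\pi i\alpha}$. A bar over a factor in the numerator of a fraction denotes the inverse modulo the denominator.

\section{Outline}

As in the proofs of the seven cubes theorem by Linnik~\cite{Linnik43} and Watson~\cite{Watson51}, we turn a pair of cubes into a square by means of the identity
\begin{equation}\label{eq:identity}
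(6m^2+v)^3+(6m^2-v)^3=432m^6+36m^2v^2,
\end{equation}
and we use the remaining cube to solve a congruence. Take $m\asymp n^{1/6}$, and let $0<z<m^2$ satisfy $z^3\equiv n\mod{m^2}$. Then it is enough to solve
\begin{equation}\label{eq:binary}
\frac{n-z^3-432m^6}{m^2}=36v^2+d^3w^2 .
\end{equation}
With seven cubes one arrives at a ternary form, which represents everything it should. A binary form represents almost no integers, and the left side of~\eqref{eq:binary} runs through a sequence too thin and irregular for us to find these integers in it. However, the left side does not involve $d$. We may therefore fix $m$ and $z$ first, and then adapt $d$ to the number obtained. Two obstructions have to be overcome.

The first is local: apart from square factors, the primes dividing the left side must split in $\Q(\sqrt{-d})$. If there are $O(\cL_2)$ such primes, the zero-free half-plane supplies a suitable $d\le\cL^{O(1)}$, however large they are.

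The second is the class group. It has been understood since Bernays that an integer with many split prime factors tends to be represented by every class in its genus. This principle underlies the work of Blomer~\cite{Blomer} and Blomer--Granville~\cite{BG} on sums of two powerful numbers, and that of Green--Soundararajan~\cite{GS}, who represent almost all integers by forms $x^2+dy^2$ with small $d$. We cannot afford an exceptional set. Instead we build a square factor $S^2$ into the left side of~\eqref{eq:binary} in advance. The primes dividing $S$ are chosen at random, in the manner of Erd\H os and R\'enyi~\cite{ER}, so that they connect all classes of a genus for every $d$ that might later be needed.

It remains to make the left side of~\eqref{eq:binary} equal to $S^2$ times a number with few prime factors. There seems to be no freedom left for this, because the modulus $m^2$ is as large as the range of $z$. We recover some by letting $m$ have $r\asymp\cL/\cL_2$ prime factors modulo each of which $n$ has three cube roots. Hooley's mean square argument~\cite{Hooley64} saves a constant factor at each of these primes. For a suitable $m$ it shows that the $3^r$ available values of $z$ are well distributed to moduli as large as $\exp(c\cL/\cL_2)$, and this is all we need.

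\section{Preparatory Lemmas}

\subsection{Small primes with prescribed residue symbols}\label{sec:primes}

By~\cite[Theorem~1.1]{OpenAI}, no Dirichlet $L$-function, and no $L$-function of a finite order Hecke character of $\Q(\sqrt{-3})$, has a zero with $\re s>7/8$. Let $\eta$ be a character of either kind, to a modulus of norm $q$. By the functional equation, the non-trivial zeros of the associated primitive $L$-function satisfy $1/8\le\re s\le7/8$. The explicit formula truncated at height $X$ (see~\cite[Chapter~5]{IK}) then gives
\begin{equation}\label{eq:pnt}
\sum_{N\fa\le X}\eta(\fa)\Lambda(\fa)=\delta_\eta X+O\big(X^{7/8}\log^2(qX)\big)\qquad(X\ge2),
\end{equation}
where $\delta_\eta$ is $1$ if $\eta$ is principal and $0$ otherwise. This is the only way in which~\cite{OpenAI} is used.

\begin{lemma}\label{lem:cubic}
There are at least $\cL$ primes $p\le\cL^{20}$ such that $p\equiv1\mod3$, $p\nmid n$, and $n$ is a cube modulo $p$.
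\end{lemma}

\begin{proof}
The cubic residue symbol $\eta(\fa)=\leg{n}{\fa}_3$ is a Hecke character of $\Q(\sqrt{-3})$ modulo $9n$, possibly principal. With $X=\cL^{20}$, we deduce from~\eqref{eq:pnt} that
\[
\sum_{\substack{N\fa\le X\\(\fa,3n)=1}}\big(1+\eta(\fa)+\eta(\fa)^2\big)\Lambda(\fa)\ge X-O(\cL^{39/2})\ge \frac X2 .
\]
Ideals whose norm is not prime contribute $O(X^{1/2}\log X)$. Hence $\gg X/\log X$ prime ideals of degree one have $\eta(\fp)=1$, and their norms are primes of the required kind.
\end{proof}

\begin{lemma}\label{lem:d}
Let $M\le n$ be odd and positive. There is a prime $d\equiv-1\mod{12}$ such that
\[
\cL<d\le\big(2^{\omega(M)}\cL^2\big)^9,\qquad d\nmid Mn,\qquad \leg{-d}{\ell}=1\quad\text{for all }\ell\mid M.
\]
\end{lemma}

\begin{proof}
Put $X=(2^{\omega(M)}\cL^2)^9$, so that $\log X\ll\cL$. The sum
\[
\sum_{\substack{j\le X\\ j\equiv-1\mod{12}}}\Lambda(j)\prod_{\ell\mid M,\ \ell>3}\Big(1+\leg{-j}{\ell}\Big)
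\]
expands into at most $4\cdot2^{\omega(M)}$ character sums with moduli dividing $12M$, of which exactly one is principal. By~\eqref{eq:pnt} it equals $X/4+O(X^{7/8+1/9})$. Higher prime powers, primes up to $\cL$ and primes dividing $Mn$ contribute $O(2^{\omega(M)}(X^{1/2}+\cL))=O(X^{2/3})$. So some other prime $j=d$ gives a positive term. The condition at $\ell=3$, if present, follows from $d\equiv-1\mod3$.
\end{proof}

\subsection{Representation by binary forms}

The aim of this subsection is the following statement. Its essential feature is that $S$ does not depend on $M$.

\begin{proposition}\label{prop:forms}
Fix integers $k,B\ge1$ and $a\in\{1,3,6\}$. For every large $n$ there is a squarefree integer $S$, with $1<S\le\exp(\cL^{1/2})$, which has the following two properties.
\begin{enumerate}
\item Each prime $p\mid S$ satisfies $p>\exp(\cL^{1/3})$, $p\equiv-1\mod{12k}$ and $\leg np=1$.
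\item Let $M\le n$ be a positive integer which is not a square, with $M\equiv-1\mod{2a}$ and $\omega(M)\le B\cL_2$. Then
\[
MS^2=a^2v^2+d^3w^2
\]
for some positive integers $v,w$ and some prime $d\le\cL^{9B+18}$.
\end{enumerate}
\end{proposition}

\begin{remark}
Property (2) would be false with $d$ bounded, because infinitely many primes are inert in each of finitely many given imaginary quadratic fields. See~\cite{KK} for a quantitative use of this obstruction.
\end{remark}

Within this subsection implied constants may depend on $k$ and $B$. Let $\cD$ be the set of primes $d\equiv-1\mod{12}$ with $\cL<d\le\cL^{9B+18}$ and $d\nmid n$. For $d\in\cD$, let $G_d$ be the class group of primitive positive definite binary forms of discriminant $-4a^2d^3$, and let $f_d\in G_d$ be the class of $a^2v^2+d^3w^2$. We have $|G_d|\le\cL^{O(1)}$. We use the classical theory as presented in~\cite[\S\S2, 3, 7]{Cox}. In particular, the genera are the cosets of the subgroup $G_d^2$ of squares, and if two classes represent $M_1$ and $M_2$, then their product represents $M_1M_2$.

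\begin{lemma}\label{lem:genus}
Let $d\in\cD$. Then $G_d^2$ has odd order. Moreover, if $M\equiv-1\mod{2a}$ is positive and $\leg{-d}{\ell}=1$ for all $\ell\mid M$, then $M$ is represented by a class in $f_dG_d^2$.
\end{lemma}

\begin{proof}
We have $a^2d^3\equiv3\mod4$ for $a=1,3$, and $a^2d^3\equiv4\mod8$ for $a=6$. The assigned characters~\cite[\S3.B]{Cox} are therefore $\leg{\cdot}{d}$, together with $\leg{\cdot}{3}$ if $3\mid a$, and $\leg{-1}{\cdot}$ if $a=6$. So there are $1$, $2$, $4$ genera for $a=1$, $3$, $6$ respectively. The case $a=1$ shows that the class number $h(-4d^3)$ is odd. By~\cite[Corollary~7.28]{Cox},
\[
|G_d|=h(-4d^3)\,a\prod_{p\mid a}\Big(1-\frac1p\leg{-4d^3}{p}\Big),
\]
which is $1$, $2$, $4$ times $h(-4d^3)$ in the three cases. Hence $|G_d^2|=h(-4d^3)$ is odd.

The integer $M$ is coprime to the discriminant, and the discriminant is a square modulo $M$. So some class in $G_d$ represents $M$~\cite[Lemma~2.5]{Cox}. The class $f_d$ represents $4a^2+d^3$, and it suffices to check that the assigned characters agree at $M$ and at $4a^2+d^3$. By quadratic reciprocity $\leg Md=\leg{-d}M=1$, while $4a^2+d^3$ is visibly a square modulo $d$. The other assigned characters have modulus dividing $2a$, and both numbers are $\equiv-1\mod{2a}$.
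\end{proof}

Put $P=\exp(\cL^{1/3})$, and define
\[
\cA=\{P<p\le2P:\ p\equiv-1\mod{12k}\},\qquad \cP=\{p\in\cA:\ \leg np=1\}.
\]
For $d\in\cD$, let $\cA_d$ be the set of $p\in\cA$ with $\leg{-d}p=1$. For $p\in\cA_d$ choose a class $h_{p,d}\in G_d$ representing $p$, and put $g_{p,d}=h_{p,d}^2$. For $p\in\cA\setminus\cA_d$ put $g_{p,d}=1$.

\begin{lemma}\label{lem:gap}
We have $|\cP|\gg P/\log P$. For every $d\in\cD$, and every character $\psi$ of $G_d$ which is non-trivial on $G_d^2$, we have
\[
\frac1{|\cP|}\sum_{p\in\cP}\Big|\frac{1+\psi(g_{p,d})}2\Big|^2\le0.93 .
\]
\end{lemma}

\begin{proof}
We detect the congruence $p\equiv-1$ by characters $\chi$ modulo $12k$ and apply~\eqref{eq:pnt}, with error terms $O(P^{7/8}\cL^2)$. The symbol $p\mapsto\leg np$ is an even Dirichlet character modulo $4n$. Its mean value on $\cA$ is thus $1+o(1)$ if its conductor divides $12k$, and $o(1)$ otherwise. The characters $\leg{-d}{\cdot}$ and $\leg{-dn}{\cdot}$ have conductors divisible by $d$, and $d\nmid12k$, so their mean values on $\cA$ are $o(1)$. It follows that, uniformly in $d$,
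\begin{equation}\label{eq:counts}
|\cP|\ge(\tfrac12+o(1))|\cA|,\qquad|\cA_d|=(\tfrac12+o(1))|\cA|,\qquad|\cP\setminus\cA_d|=(\tfrac12+o(1))|\cP|.
\end{equation}
This gives the first assertion.

Now let $\xi$ be any non-trivial character of $G_d$ of odd order. The group $G_d$ is the class group of the order of conductor $2ad$ in $K=\Q(\sqrt{-d})$. So $\xi$ may be viewed as a Hecke character of $K$ modulo $2ad$ with $\xi(\bar\fa)=\xi(\fa)^{-1}$, and its values at the two primes above $p\in\cA_d$ are $\xi(h_{p,d})^{\pm1}$. For $\chi$ modulo $12k$, the character $\eta=\xi\cdot(\chi\circ N)$ is not real. Indeed, otherwise $\xi^2=\bar\chi^2\circ N$ would be invariant under $\fa\mapsto\bar\fa$, which forces $\xi^4=1$. Hence $L(s,\eta)$ has no pole and no exceptional zero. Its conductor is at most $(\log P)^{O(1)}$, so the classical prime number theorem for Hecke characters~\cite[Theorems~5.13 and~5.35]{IK} gives $\sum_{P<N\fp\le2P}\eta(\fp)=o(P/\log P)$, uniformly in $d$ and $\eta$. Multiplying by $\chi(-1)$ and summing over $\chi$, we obtain
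\begin{equation}\label{eq:xi}
\sum_{p\in\cA_d}\re\xi(h_{p,d})=o(|\cA_d|).
\end{equation}

By Lemma~\ref{lem:genus}, both $\psi^2$ and $\psi^4$ are non-trivial of odd order. Write $X_p=\re\psi(g_{p,d})$, so that $2X_p^2=1+\re\psi^4(h_{p,d})$ for $p\in\cA_d$. By~\eqref{eq:xi}, the mean values of $X_p$ and $X_p^2$ on $\cA_d$ are $o(1)$ and $\frac12+o(1)$. By the Cauchy--Schwarz inequality, the mean value of $\max(X_p,0)=(|X_p|+X_p)/2$ on $\cA_d$ is at most $2^{-3/2}+o(1)$. With~\eqref{eq:counts} this yields
\[
\sum_{p\in\cP}X_p\le|\cP\setminus\cA_d|+\big(2^{-3/2}+o(1)\big)|\cA_d|\le0.86\,|\cP|.
\]
The lemma follows, since $|1+\psi(g_{p,d})|^2/4=(1+X_p)/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
Let $s=\lceil\cL_2^2\rceil$, and choose $p_1,\dots,p_s\in\cP$ independently and uniformly at random. For a character $\psi$ of $G_d$ put
\[
\Pi(\psi)=\prod_{i=1}^s\frac{1+\psi(g_{p_i,d})}2 .
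\]
Let $\sum^*$ indicate a sum over the characters which are non-trivial on $G_d^2$. By Lemma~\ref{lem:gap}, the expectation of
\[
\sum_{d\in\cD}|G_d|\ \sideset{}{^*}\sum_{\psi}|\Pi(\psi)|^2
\]
is at most $\cL^{O(1)}(0.93)^s=o(1)$. The probability that two of the $p_i$ coincide is at most $s^2/|\cP|=o(1)$. We can therefore fix distinct $p_1,\dots,p_s$ for which the displayed sum is less than $1$. By the Cauchy--Schwarz inequality, $\sum^*_\psi|\Pi(\psi)|<1$ for every $d\in\cD$. Each character trivial on $G_d^2$ has $\Pi(\psi)=1$. So for every $d\in\cD$ and every $\gamma\in G_d^2$,
\begin{equation}\label{eq:cover}
\frac{|G_d|}{2^s}\,\#\Big\{I\subset\{1,\dots,s\}:\ \prod_{i\in I}g_{p_i,d}=\gamma\Big\}
=\sum_\psi\bar\psi(\gamma)\Pi(\psi)\ge1-\sideset{}{^*}\sum_\psi|\Pi(\psi)|>0.
\end{equation}
Put $S=p_1\cdots p_s$. Then $S\le(2P)^s\le\exp(\cL^{1/2})$, and (1) holds.

Let $M$ be as in (2), and let $d$ be the prime given by Lemma~\ref{lem:d}. Since $2^{\omega(M)}\le\cL^B$, we have $d\in\cD$. By Lemma~\ref{lem:genus}, $M$ is represented by a class $g$ with $f_dg^{-1}\in G_d^2$. By~\eqref{eq:cover},
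\[
f_d=g\prod_{i\in I}h_{p_i,d}^2
\]
for some set $I$ of indices with $p_i\in\cA_d$. Thus $f_d$ represents $M\prod_{i\in I}p_i^2$. Multiplying both variables by $\prod_{i\notin I}p_i$, we get $MS^2=a^2v^2+d^3w^2$ with integers $v,w\ge0$. Finally $v\ne0$ because $d\nmid MS$, and $w\ne0$ because $M$ is not a square.
\end{proof}

\subsection{Equidistribution of cube roots}\label{sec:roots}

Let $b$ be a product of $r$ distinct primes of the kind found in Lemma~\ref{lem:cubic}. Let $\cR$ be the set of solutions of $\nu^3\equiv n\mod{b^3}$. It has $3^r$ elements, and they are distinct modulo $b$. Suppose that $q=q_1q_2$, where $q_1\mid b$ and $(q_2,b)=1$, and that $(t,b)=1$. We write $D(q,t)$ for the discrepancy of the points
\[
\frac{\nu\,\overline{q_2t^2}}{q_1b^2}\mod1\qquad(\nu\in\cR),
\]
that is, the supremum over all arcs of $\mathbb R/\mathbb Z$ of the absolute difference between the proportion of the points in the arc and the length of the arc. The next lemma is a form of Hooley's argument~\cite{Hooley64} which is uniform in $n$.

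\begin{lemma}\label{lem:hooley}
Let $T\ge b^3$, and let $\cT$ be a non-empty set of integers in $[T,2T]$ coprime to $b$. For each $q$ as above,
\[
\frac1{|\cT|}\sum_{t\in\cT}D(q,t)\ll\Big(\frac T{|\cT|}\Big)^{1/2}\Big(\frac23\Big)^{r/3},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $Q=q_1b^2$ and $W(j)=3^{-r}\sum_{\nu\in\cR}\e(j\nu/Q)$. The elements of $\cR$ are distinct modulo $Q$, so
\[
\sum_{j\mod Q}|W(j)|^2=3^{-r}Q .
\]
Let $h\ge1$. As $Q$ is odd and has $r$ distinct prime factors, the map $t\mapsto h\overline{q_2t^2}$ on the units modulo $Q$ takes each value at most $2^r(h,Q)\le2^rh$ times. Each class modulo $Q$ contains at most $2T/Q$ elements of $\cT$. Therefore
\[
\sum_{t\in\cT}\big|W(h\overline{q_2t^2})\big|^2\le2hT\Big(\frac23\Big)^r .
\]
For any integer $H\ge1$, the Erd\H os--Tur\'an and Cauchy--Schwarz inequalities now give
\[
\frac1{|\cT|}\sum_{t\in\cT}D(q,t)\ll\frac1H+\sum_{h\le H}\frac1{h|\cT|}\sum_{t\in\cT}\big|W(h\overline{q_2t^2})\big|
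\ll\frac1H+\Big(\frac{HT}{|\cT|}\Big)^{1/2}\Big(\frac23\Big)^{r/2}.
\]
We take $H=\lceil(3/2)^{r/3}\rceil$.
\end{proof}

\section{Argument for the representations}

Sections~\ref{sec:setup} to~\ref{sec:root} concern Theorem~\ref{thm:main}. Both theorems are then deduced in Section~\ref{sec:end}.

\subsection{Initial setup}\label{sec:setup}

Put $(a,\lambda)=(6,1)$ if $n$ is even, and $(a,\lambda)=(3,2)$ if $n$ is odd. In either case $a\lambda=6$ and $n+\lambda^2$ is odd. Let $S$ be given by Proposition~\ref{prop:forms} with this $a$, with $k=1$ and with $B=10^5$. Define
\[
V=24S^3,\qquad r=\Big\lfloor\frac{\cL}{2000\,\cL_2}\Big\rfloor,\qquad Y=\Big(\frac32\Big)^{r/9}.
\]
Then
\begin{equation}\label{eq:sizes}
\frac{\cL}{\log Y}\le50000\,\cL_2,\qquad V=o(Y),\qquad Y=n^{o(1)}.
\end{equation}
Let $b$ be a product of $r$ distinct primes from Lemma~\ref{lem:cubic}, and keep the notation of Section~\ref{sec:roots}. We have $b\le\cL^{20r}\le n^{1/100}$. The primes dividing $b$ are $\equiv1\mod3$ and those dividing $S$ are $\equiv2\mod3$, so $(b,V)=1$.

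Put $T=(n/1700)^{1/6}/b$, so that $T\ge n^{1/7}\ge b^3$. Let $\cT$ be the set of primes $t\in[T,1.09\,T]$ such that
\[
t\equiv2\mod3,\qquad t\nmid n,\qquad\big(n-432(bt)^6,S\big)=1 .
\]
The second condition excludes at most seven primes. The third excludes at most six classes modulo each $p\mid S$, and hence $O(T\cL\exp(-\cL^{1/3}))$ integers in all. By the prime number theorem for progressions modulo $3$, we conclude that $|\cT|\gg T/\cL$.

\subsection{Choosing the modulus}

Let $\mathcal Q$ consist of $V$ and of the numbers $Vp$ with $p\le Y$ and $p\nmid V$. Each $q\in\mathcal Q$ factors as $q_1q_2$ with $q_1=(q,b)$ and $(q_2,b)=1$. By Lemma~\ref{lem:hooley}, the mean value of $\sum_{q\in\mathcal Q}D(q,t)$ over $t\in\cT$ is $O(Y\cdot\cL^{1/2}Y^{-3})$. We may therefore fix $t\in\cT$ with
\begin{equation}\label{eq:disc}
\sum_{q\in\mathcal Q}D(q,t)\le\frac1Y .
\end{equation}
By~\eqref{eq:sizes}, the prime $t$ exceeds every $q\in\mathcal Q$. Put $m=bt$. Then $(m,V)=1$, and since $1.09^6<1.7$ we have
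\begin{equation}\label{eq:m}
1000\,m^6\le n\le1700\,m^6 .
\end{equation}

Let $\tau$ be the cube root of $n$ modulo $t^2$, which exists because $t\equiv2\mod3$ and $t\nmid n$. For $\nu\in\cR$, define the integer $z_\nu$ by
\[
0\le z_\nu<m^2,\qquad z_\nu\equiv\nu\mod{b^2},\qquad z_\nu\equiv\tau\mod{t^2}.
\]
Then $z_\nu^3\equiv n\mod{m^2}$, and in particular $z_\nu>0$.

\begin{lemma}\label{lem:count}
For $q=q_1q_2\in\mathcal Q$ and any integer $u$,
\[
\Big|3^{-r}\#\big\{\nu\in\cR:\ z_\nu\equiv\nu\mod{q_1b^2},\ z_\nu\equiv u\mod{q_2}\big\}-\frac1q\Big|\le D(q,t).
\]
\end{lemma}

\begin{proof}
The moduli $q_1b^2$, $t^2$ and $q_2$ are pairwise coprime, and their product is $qm^2$. Let $\rho_\nu\in[0,qm^2)$ be congruent to $\nu$, $\tau$ and $u$ to these three moduli respectively. Then $\rho_\nu\equiv z_\nu\mod{m^2}$. The two conditions in the statement say that $z_\nu=\rho_\nu$, which holds if and only if $\rho_\nu/(qm^2)\in[0,1/q)$. By the Chinese remainder theorem,
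\[
\frac{\rho_\nu}{qm^2}\equiv\frac{\nu\,\overline{q_2t^2}}{q_1b^2}+\beta\mod1,
\]
where $\beta$ does not depend on $\nu$. So we are counting those points in the definition of $D(q,t)$ which lie in a certain arc of length $1/q$.
\end{proof}

\subsection{Choosing the root}\label{sec:root}

\begin{lemma}\label{lem:root}
There are positive integers $z<m^2$ and $M\le n$ such that
\[
n-z^3-432m^6=(\lambda mS)^2M,\qquad M\equiv-1\mod{2a},\qquad\omega(M)\le10^5\cL_2 .
\]
\end{lemma}

\begin{proof}
The number $n-432m^6$ is coprime to $S$, and $3\nmid\varphi(S^3)$. So there is a class $u$ modulo $V$ with
\[
u\equiv n+\lambda^2\mod{24},\qquad u^3\equiv n-432m^6-S^2\mod{S^3}.
\]
Let $\cR_0$ be the set of $\nu\in\cR$ with $z_\nu\equiv u\mod V$. By Lemma~\ref{lem:count} with $q=V$, together with~\eqref{eq:disc} and~\eqref{eq:sizes},
\begin{equation}\label{eq:R0}
|\cR_0|=(1+o(1))\frac{3^r}V .
\end{equation}

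For $\nu\in\cR_0$ put $N_\nu=n-z_\nu^3-432m^6$. This is a multiple of $m^2$, and $0<N_\nu\le n$ by~\eqref{eq:m}. Every odd number is congruent to its cube modulo $24$, so the choice of $u$ gives
\[
N_\nu\equiv-\lambda^2\mod{24},\qquad N_\nu\equiv S^2\mod{S^3}.
\]
Hence $M_\nu=N_\nu/(\lambda mS)^2$ is an integer coprime to $S$. As $(mS)^2\equiv1\mod{24}$, we have $M_\nu\equiv-1$ modulo $24/\lambda^2$, and so modulo $2a$. In particular $(M_\nu,V)=1$.

Let $p\le Y$ with $p\nmid V$, and suppose that $p\mid M_\nu$. If $p\nmid b$, then $z_\nu^3\equiv n-432m^6\mod p$, which confines $z_\nu$ to at most three classes modulo $Vp$. If $p\mid b$, then $p^3\mid N_\nu$ and $p^3\mid m^6$, so $z_\nu^3\equiv n\mod{p^3}$. Since $z_\nu\equiv\nu\mod p$, Hensel's lemma gives $z_\nu\equiv\nu\mod{p^3}$, and thus $z_\nu\equiv\nu\mod{pb^2}$. In both cases Lemma~\ref{lem:count} with $q=Vp$ shows that
\[
\#\{\nu\in\cR_0:\ p\mid M_\nu\}\le3^{r+1}\Big(\frac1{Vp}+D(Vp,t)\Big).
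\]
We sum over $p$, using Mertens' estimate, \eqref{eq:disc} and~\eqref{eq:R0}, and find that
\[
\sum_{\nu\in\cR_0}\#\{p\le Y:\ p\mid M_\nu\}\le3^{r+1}\Big(\frac{\cL_2+O(1)}V+\frac1Y\Big)\le4\cL_2|\cR_0| .
\]
So for some $\nu\in\cR_0$, at most $4\cL_2$ primes up to $Y$ divide $M_\nu$. By~\eqref{eq:sizes}, at most $50000\,\cL_2$ larger primes divide it. We take $z=z_\nu$ and $M=M_\nu$.
\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z$ and $M$ be as in Lemma~\ref{lem:root}. Since $M\equiv2\mod3$, it is not a square. Proposition~\ref{prop:forms} gives $MS^2=a^2v^2+d^3w^2$, with $v,w\ge1$ and a prime $d\le\cL^{10^6}$. Multiplying by $(\lambda m)^2$ and recalling that $a\lambda=6$, we obtain
\[
n=z^3+432m^6+36m^2v^2+d^3(\lambda mw)^2 .
\]
By~\eqref{eq:m} we have $36m^2v^2<1268\,m^6<36^2m^6$, so that $v<6m^2$. The identity~\eqref{eq:identity} now gives
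\[
n=(6m^2+v)^3+(6m^2-v)^3+z^3+d^3(\lambda mw)^2,
\]
and all four terms are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kth}]
Let $S$ be given by Proposition~\ref{prop:forms} with the given $k$, with $a=1$ and with $B=2k$. For $p\mid S$ we have $p\nmid k$, $(k,p-1)\le2$ and $\leg np=1$. So $n$ is a non-zero $k$-th power modulo $p$. By Hensel's lemma there is a class $u$ modulo $V'=2S^3$ with
\[
u\equiv n+1\mod2,\qquad u^k\equiv n+S^2\mod{S^3}.
\]
Put $Z=(n/2)^{1/k}$, and consider the $(1+o(1))Z/V'$ integers $1\le z\le Z$ with $z\equiv u\mod{V'}$. For each of them, $M_z=(n-z^k)/S^2$ is a positive odd integer with $M_z\equiv-1\mod S$. The primes dividing $S$ are $\equiv3\mod4$, so $M_z$ is not a square.

A prime $p\le Z^{1/2}$ divides $M_z$ for no $z$ if $p\mid V'$, and for at most $k(Z/(V'p)+1)=(k+o(1))Z/(V'p)$ values of $z$ otherwise. Hence some $M_z$ has at most $(k+o(1))\cL_2$ distinct prime factors up to $Z^{1/2}$. It has $O(k)$ larger ones, so $\omega(M_z)\le2k\cL_2$. Proposition~\ref{prop:forms} then gives $n-z^k=v^2+d^3w^2$, with $v,w\ge1$ and a prime $d\le\cL^{18k+18}$.
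\end{proof}

\end{document}
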